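\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\pparagraph}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\mpc}{\textsf{MPC}}
\newcommand{\ampc}{\textsf{AMPC}}
\newcommand{\OCTC}{\textsc{1v2-Cycle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\core}{\mathcal{C}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GIP}{\mathrm{GIP}}

\title{The 1-vs-2 cycle conjecture holds for\\ stable Massively Parallel Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
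\maketitle

\begin{abstract}
The 1-vs-2 cycle conjecture says that machines with $n^{\eps}$ memory need $\Omega(\log n)$ rounds to tell one cycle from two. Charikar, Ma, and Tan proved an unconditional bound of $\Omega(1/\eps)$ rounds. We prove the conjectured $\Omega(\log n)$ bound for all \emph{stable} algorithms: those in which a small random change to the graph is unlikely to alter what any given machine receives. The bound allows:
\begin{itemize}
\item[$\circ$] \textsl{Arbitrary messages}, with unbounded local computation and any polynomial number of machines.
\item[$\circ$] \textsl{Global aggregation}, in which an $n^{\Omega(1)}$-bit sum over all machines is broadcast in every round. These sums may be as sensitive to the input as the algorithm likes.
\end{itemize}
Such algorithms can do more than follow paths. They solve the \emph{directed} version of the problem in one round, by computing the sign of a permutation, and the same idea shows that the conjecture is false for directed cycles in the standard model.

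Our theorem also gives an unconditional separation between adaptive and non-adaptive Massively Parallel Computation. The proof combines round elimination, a counting lemma for sensitive blocks, and multiparty communication complexity. The conjecture for unrestricted algorithms remains open.
\end{abstract}

\section{Introduction}

In Massively Parallel Computation ($\mpc$)~\cite{KSV,GSZ,BKS}, the input is spread over many machines that compute in synchronous rounds. Local computation is free, but a machine may send and receive only $S$ words per round. For graphs on $n$ vertices the main regime is $S=n^{\eps}$, and the goal is to minimize the number of rounds.

The basic open question is whether connectivity needs $\Omega(\log n)$ rounds. This is conjectured even when the graph is promised to be either one cycle or two~\cite{YV}. Many conditional lower bounds rest on this \emph{1-vs-2 cycle conjecture}~\cite{YV,GKU,NS}.

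\pparagraph{Our contributions.} We prove the conjecture for a class of algorithms defined by a sensitivity condition. The condition does not restrict what messages mean or how they are combined, and it exempts a polynomial amount of global communication. The class contains a fast algebraic algorithm for directed cycles, so the lower bound has to rule out cancellation as well as path-following.

\subsection{Background and motivation}

\noindent{\bf The polynomial method.} Roughgarden, Vassilvitskii, and Wang~\cite{RVW} showed that $R$ rounds compute only functions of degree at most $S^R$, and deduced that connectivity needs $\Omega(\log_S n)$ rounds. Charikar, Ma, and Tan~\cite{CMT} extended this bound to the promise problem $\OCTC$. They also extended it to the adaptive model $\ampc$ of Behnezhad et al.~\cite{BDE}, where it is tight. Degree arguments stop at $O(\log_S n)$ rounds, which is a constant for $S=n^\eps$.

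There is a reason for this. Polynomially many machines can simulate $\mathsf{NC}^1$ in $O(1)$ rounds~\cite{RVW}, and the cycle problem is in logarithmic space~\cite{CM,NS}. So any superconstant lower bound against all such algorithms would prove $\mathsf{L}\not\subseteq\mathsf{NC}^1$.

\pparagraph{Restricted algorithms.} Logarithmic lower bounds are known when the form of the messages is prescribed. Beame, Koutris, and Suciu~\cite{BKS} treat tuple-based algorithms that must output paths or component labels. Jacob, Lieber, and Sitchinava~\cite{JLS} analyze a restricted game for list ranking.

The closest work is that of Im and Moseley~\cite{IM}, who prove an $\Omega(\log n)$ bound for $\OCTC$ itself. Their algorithms store only subpaths of the input, combine two subpaths only when they touch, and route each subpath according to its own contents and history. They may answer only after a machine holds a path of length $n/2$. These rules exclude sketches, parities, and any other way of reaching the answer without finding a long path.

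In circuit complexity, Rossman~\cite{Ros} proved that polynomial-size AND/OR circuits need depth $\Omega(\log k)$ for distance-$k$ connectivity when $k\le\log\log n$. See~\cite{COST} for bounds at larger $k$. These results do not allow arbitrary gates or sums.

\pparagraph{Long paths are not always necessary.} The following observation shows that the rules above leave out real algorithms.

\begin{theorem}[Directed cycles are easy]\label{thm:directed}
For every constant $\eps\in(0,1)$, one directed cycle can be distinguished from two directed cycles in $O(1/\eps)$ rounds of $\mpc$, with $S=n^\eps$ and $O_\eps(n)$ words of total memory.
\end{theorem}

The two cases are permutations of opposite sign, and the sign is the parity of the number of inversions. These facts are classical, but we have not seen the consequence for $\mpc$ stated. Any proof of the conjecture has to fail on directed cycles. In particular, it is not enough to show that no machine learns a long path.

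\subsection{This work}

Write $\OCTC_a$ for the problem of distinguishing an undirected $n$-cycle from two disjoint cycles of lengths $a$ and $n-a$. The case $a=n/2$ is the problem of~\cite{CMT}.

To \emph{splice} a graph, choose $J$ random paths, cut the edges at their ends, and reconnect the loose ends in any way. An algorithm is \emph{$(\delta,J)$-stable} if, on almost every graph, a splice can change the inbox of any given machine with probability at most $n^{-\delta}$. We also give the algorithm \emph{$B$-bit aggregation}: in each round, every machine contributes an element of a commutative monoid of size at most $2^B$, and the sum is broadcast. Stability is measured with the broadcasts held fixed. Section~\ref{sec:model} has the definitions.

\begin{theorem}[Logarithmic lower bound for stable algorithms]\label{thm:main}
Fix $C\ge1$ and $\delta\in(0,1/3]$. There is a constant $J=O((C/\delta)^2)$ such that the following holds for all large $n$, all $1\le B\le n^{\delta/8}$, and all $3\le a\le n/2$. A randomized $(\delta,J)$-stable algorithm with at most $n^C$ machines and $B$-bit aggregation that solves $\OCTC_a$ with error at most $1/3$ needs
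\[
\frac{\log\min\{a/B,\;n^{\delta/8}\}}{4\log J}-O_{C,\delta}(1)
\]
rounds. For $a\ge n^{\delta/4}$, and in particular for $a=n/2$, this is $\Omega(\log n)$. The bound holds even if vertex $1$ is promised to lie on the cycle of length $a$ in the two-cycle case.
\end{theorem}

The theorem needs no bound on I/O capacity, because stability takes its place. It is tight for $n^{\delta/4}\le a\le n^{1-2\delta}$, where path doubling is stable and takes $O(\log n)$ rounds.

Stability holds whenever each inbox has a certificate of at most $n^{1-2\delta}$ edges. It also holds when short paths are routed by hashing their contents. The inversion-counting algorithm for directed cycles needs just one round and one aggregated bit, and each of its machines reads only two edges.

\subsubsection{Extensions and implications}

The polynomial method shows that \emph{every} $\mpc$ algorithm is stable during its first $\Theta(\log_S n)$ rounds. This gives a result with no stability hypothesis.

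\begin{theorem}[Adaptivity helps]\label{thm:sep}
Let $2\lceil\log n\rceil\le S\le n$. There is a promise problem on $2$-regular graphs, given by adjacency lists, that $\ampc$ solves in one round, and for which every randomized $\mpc$ algorithm with $n^{O(1)}$ machines needs $\Omega(\min\{\log S,\log_S n\})$ rounds.
\end{theorem}

The gap is $\Omega(1/\eps)$ for $S=n^{\eps}$ and $\Omega(\sqrt{\log n})$ for $S=2^{\sqrt{\log n}}$. As in~\cite{CMT}, algorithms must respect the I/O capacity on all inputs, including those outside the promise.

\pparagraph{What we do not prove.} Theorem~\ref{thm:main} does not settle the unrestricted conjecture. Some natural steps are unstable, such as placing all records on machines by their exact global rank. For $a=n/2$, the usual contraction algorithms also become unstable in their last rounds, when one machine summarizes more than $n^{1-\delta}$ edges. In that case the theorem says that an algorithm cannot finish in $o(\log n)$ rounds while remaining stable.

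Neither of our two hypotheses can be dropped without proving $\mathsf{L}\not\subseteq\mathsf{NC}^1$. For stability this is the barrier of~\cite{RVW}. For commutativity, suppose aggregation could take ordered products in $\Sym_5$. By Barrington's theorem~\cite{Bar}, one round in which each machine reads one input bit would then evaluate any $\mathsf{NC}^1$ function.

\subsubsection{Our approach and techniques}

We hide five long parallel wires in a random graph. At each \emph{site} along them, the wires are permuted or cut. The proof has three parts.

\begin{itemize}[leftmargin=0.5cm]
\item[$\circ$] \textsl{Round elimination.} We maintain that each inbox depends on fewer than $K$ sites, for a constant $K$, and keep a constant fraction of the sites in each round. Suppose a new inbox depended on $K$ surviving sites. Then $K$ of its messages would witness this, and we could cut the wires at regular intervals without changing those messages. After the cuts, the $K$ sites lie at independent random places in the graph. A stable inbox is unlikely to react to all of them.

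\item[$\circ$] \textsl{Sensitive blocks.} Stability controls one splice at a time, whereas an inbox could react to many splices jointly. We show that a joint reaction to $b$ splices has probability exponentially small in $b$. This tail is strong enough for a union bound over all possible broadcasts, after we freeze a few sites.

\item[$\circ$] \textsl{Multiparty communication.} Each broadcast is now a sum of terms that depend on fewer than $K$ sites, so $K$ number-on-the-forehead players can compute it cheaply. We write generalized inner product on the surviving sites. We then close up the wires so that the number of cycles reveals its value. This closure has no consistent orientation, and it is the one step that fails for directed cycles.
\end{itemize}

Several ingredients have precedents. Random segments at geometrically growing scales appear in~\cite{IM}, and the dependence of gates on a planted path is central to~\cite{Ros}. The counting lemma is in the spirit of the bounds on small sensitive blocks in~\cite{KK,BLTV}. The simulation of a sum by players is due to H{\aa}stad and Goldmann~\cite{HG}. The closure is similar to the gadgets used for logspace hardness in~\cite{CM,NS}.

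\section{The model}\label{sec:model}

Let $\G_n$ be the set of simple $2$-regular graphs on $[n]$. Logarithms are to base $2$. Throughout, $n$ is large compared with all constants.

\pparagraph{Algorithms with aggregation.} An $R$-round deterministic algorithm has a set of machines and a commutative monoid $\A$ with $|\A|\le 2^B$. The first inbox of each machine is a fixed set of entries of the adjacency matrix. For example, it may be one row, which amounts to an adjacency list.

In round $t$, each machine sees its inbox and the earlier broadcasts $\beta_1,\dots,\beta_{t-1}$. It computes arbitrary messages for any machines, itself included, and an element of $\A$. The broadcast $\beta_t$ is the sum of these elements. The next inbox of a machine is the list of messages sent to it, with their senders. The output is a function of $\beta_1,\dots,\beta_R$. A randomized algorithm is a distribution over deterministic ones.

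Ordinary $\mpc$ is the case in which the machines ignore the broadcasts and the answer is announced by a one-bit OR. Larger monoids give counters, minima, and linear sketches of everything the machines hold.

For $h\in\A^R$ and $G\in\G_n$, let $I_t(M,h,G)$ be the inbox of machine $M$ in round $t$ when the machines are told $h_1,h_2,\dots$ in place of the true broadcasts. It depends on $h$ only through $h_1,\dots,h_{t-2}$.

\pparagraph{Stability.} A \emph{dart} of $G\in\G_n$ is an edge with a direction, so there are $2n$ darts. Given $L\ge1$, a dart $(v_0,v_1)$ extends to a unique non-backtracking walk $v_0,v_1,\dots,v_{L+1}$. Its \emph{boundary edges} are $v_0v_1$ and $v_Lv_{L+1}$. If the dart is uniform, then every vertex and every edge of this walk is uniform. A \emph{reconnection} for a tuple of darts is any graph in $\G_n$ that contains all edges of $G$ other than their boundary edges.

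\begin{definition}[Stable algorithm]
A function $f$ on $\G_n$ is \emph{$(\delta,J)$-stable at $G$} if for every $L\le n^\delta$, over $J$ independent uniform darts of $G$,
\[
\Pr[\text{some reconnection $G'$ has } f(G')\ne f(G)]\le n^{-\delta}.
\]
A deterministic algorithm is \emph{$(\delta,J)$-stable} if, for all $t$, $M$ and $h$, the function $I_t(M,h,\cdot)$ is $(\delta,J)$-stable at all but an $e^{-n^\delta}$ fraction of $\G_n$. A randomized algorithm is stable if every algorithm in its support is.
\end{definition}

We give two sufficient conditions. In both, $J$ is any constant.

\begin{lemma}[Short certificates]\label{lem:cert}
Suppose $G$ has a set of $d\le n^{1-\delta}/(2J)$ edges such that $f$ is constant on all graphs in $\G_n$ containing them. Then $f$ is $(\delta,J)$-stable at $G$.
\end{lemma}

\begin{proof}
Each of the $2J$ boundary edges lies in the set with probability $d/n$.
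\end{proof}

For example, give each vertex a machine, compute the $a$-th successor of every dart by repeated doubling, and aggregate the OR of the events that a dart returns to itself. This solves $\OCTC_a$ in $O(\log a)$ rounds. Each inbox is determined by the $O(a)$ edges nearest its vertex, so the algorithm is stable for $a\le n^{1-2\delta}$.

\begin{lemma}[Routing by hashing]\label{lem:hash}
Let $\delta\le1/5$ and $n^{4\delta}\le P\le n^{O(1)}$. Assign every sequence of at most $k=n^\delta$ distinct vertices to one of $P$ machines, independently and uniformly. With probability $1-o(1)$, for every machine $M$, the set of paths of $G$ assigned to $M$ is $(\delta,J)$-stable at all but an $e^{-n^\delta}$ fraction of the graphs $G\in\G_n$.
\end{lemma}

\begin{proof}
Fix $G$, $M$ and $L$. Let $w_\rho$ be the probability, over the darts, that some reconnection creates or destroys the path $\rho$. Such a path contains an endpoint of a boundary edge, so $w_\rho\le4Jk/n$. A tuple of darts has $O_J(1)$ reconnections, each affecting $O_J(k^2)$ paths, so $\sum_\rho w_\rho=O_J(k^2)$.

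The probability in the definition of stability is at most the sum of $w_\rho$ over the paths assigned to $M$. This sum has mean $O_J(k^2/P)=o(n^{-\delta})$. By the Chernoff bound, it exceeds $n^{-\delta}$ with probability $2^{-\Omega(n^{1-2\delta})}$. Sum over $M$ and $L$, average over $G$, and apply Markov's inequality.
\end{proof}

\section{A Logarithmic Round Lower Bound via Multiparty Communication}

We set
\[
K=\lceil 20C/\delta\rceil,\qquad Q=K^2+1,\qquad J=5Q.
\]
Let $R\ge1$ be the number of rounds. The instances have a length parameter $\ell$, which is a multiple of $Q^R$ and satisfies
\begin{equation}\label{eq:ell}
BR\le\ell\le\min\{a/3,\;n^{\delta/4}\}.
\end{equation}

\subsection{The Hard Instances}

There are $5\ell$ \emph{wire vertices} $v_{i,\alpha}$, for columns $i\in[\ell]$ and $\alpha\in[5]$. Write $p_\alpha=v_{1,\alpha}$ and $q_\alpha=v_{\ell,\alpha}$. The remaining vertices form the \emph{background}. The first and last columns are closed up by:
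\begin{itemize}
\item[$\circ$] the edges $q_1q_2$, $q_4q_5$ and $p_5q_3$;
\item[$\circ$] a path from $p_1$ to $p_2$ through $a-2\ell$ background vertices;
\item[$\circ$] a path from $p_3$ to $p_4$ through the other $n-a-3\ell$ background vertices.
\end{itemize}

\emph{Site} $i\in[\ell-1]$ lies between columns $i$ and $i+1$. It is a \emph{level-$t$ site} if $Q^t$ divides $i$, so the levels are nested. Each site $i$ has five \emph{anchors}, which are darts $(x_{i,\alpha},y_{i,\alpha})$ with both ends in the background. All anchors are pairwise vertex-disjoint.

Let $\Sigma=\Sym_5\cup\{\bot\}$, so $|\Sigma|=121$. A \emph{configuration} $z\in\Sigma^{\ell-1}$ defines a graph $G(z)\in\G_n$ as follows.
\begin{itemize}
\item[$\circ$] If $z_i\in\Sym_5$, add the edges $v_{i,\alpha}v_{i+1,z_i(\alpha)}$ for $\alpha\in[5]$.
\item[$\circ$] If $z_i=\bot$, the site is \emph{cut}. For each $\alpha$, delete the edge $x_{i,\alpha}y_{i,\alpha}$ and add $v_{i,\alpha}x_{i,\alpha}$ and $y_{i,\alpha}v_{i+1,\alpha}$.
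\end{itemize}
Every entry of the adjacency matrix of $G(z)$ depends on at most one site.

\begin{claim}\label{clm:close}
Let $\tau=(1\,3)(4\,5)$, and suppose no site is cut. If the permutations compose to $\id$, then $G(z)$ consists of cycles of lengths $a$ and $n-a$, with $p_1$ on the first. If they compose to $\tau$, then $G(z)$ is one cycle.
\end{claim}

\begin{proof}
Write $\sim$ for a wire and $-$ for a closing edge or path. For $\id$ the cycles are
\[
p_1-p_2\sim q_2-q_1\sim p_1\qquad\text{and}\qquad p_3-p_4\sim q_4-q_5\sim p_5-q_3\sim p_3.
\]
For $\tau$ the single cycle is
\[
p_1-p_2\sim q_2-q_1\sim p_3-p_4\sim q_5-q_4\sim p_5-q_3\sim p_1.\qedhere
\]
\end{proof}

A \emph{random embedding} names the vertices and places the anchors. Give $p_1$ the name $1$, and name the other vertices by a uniformly random bijection. Then choose the anchors one at a time, each uniformly among the available darts. For every $t$, handle the level-$t$ sites before the sites that are not of level $t$.

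\subsection{Stable Algorithms Depend on Few Sites}

A \emph{target} is a configuration $z^*$ with no cuts that equals $\id$ outside the level-$R$ sites. For a set $F$ of level-$t$ sites, let $\Omega_t(F)$ be the set of configurations that agree with $z^*$ on $F$ and on all sites not of level $t$. This is a product set and it contains $z^*$. A function on a product set \emph{depends on} a coordinate if changing that coordinate alone can change its value. Put
\[
\phi_t=Q^{2t}(BR+10).
\]
The next theorem is proved in Section~\ref{sec:elim}.

\begin{theorem}[Round elimination]\label{thm:elim}
Fix a deterministic $(\delta,J)$-stable algorithm with at most $n^C$ machines, and assume~\eqref{eq:ell}. With probability $1-o(1)$ over the embedding, the following holds for every target $z^*$ and every $h\in\A^R$. There are sets $F_0=\emptyset,F_1,\dots,F_R$, where $F_t$ consists of at most $\phi_t$ level-$t$ sites, such that for $1\le t\le R$:
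\begin{enumerate}[label=(\roman*)]
\item For every machine $M$, the function $z\mapsto I_t(M,h,G(z))$ on $\Omega_t(F_t)$ depends on fewer than $K$ sites.
\item A deterministic procedure finds $F_t$ and $z^*|_{F_t}$ from the embedding, $F_{t-1}$, $z^*|_{F_{t-1}}$ and $h_1,\dots,h_{t-2}$. It reads $z^*$ at no more than $\phi_t$ level-$R$ sites.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

The generalized inner product of $\xi\in\{0,1\}^{m\times K}$ is $\GIP(\xi)=\bigoplus_{i=1}^m\bigwedge_{j=1}^K\xi_{ij}$. In the number-on-the-forehead model, player $j$ sees every column of $\xi$ except column $j$, and all communication is by broadcast. We use two published results.

\begin{fact}[Babai, Nisan, and Szegedy~\cite{BNS}]\label{fact:bns}
A deterministic $K$-player protocol that computes $\GIP$ on at least $3/5$ of the inputs communicates $\Omega(m/4^K)-O(1)$ bits.
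\end{fact}

\begin{fact}[Barrington~\cite{Bar}]\label{fact:bar}
For every $5$-cycle $\sigma$ there is a sequence of $O(K^2)$ elements of $\Sym_5$, each a function of one of $K$ input bits, whose product is $\sigma$ if all the bits are $1$ and is $\id$ otherwise.
\end{fact}

The $5$-cycles generate the alternating group, which contains $\tau$. By concatenation, Fact~\ref{fact:bar} therefore also holds with $\tau$ in place of $\sigma$. Since $\tau^2=\id$, concatenating $m$ such sequences gives $\lambda=O_K(m)$ permutations, each a function of one bit of $\xi$, with product $\tau^{\GIP(\xi)}$. We may assume $\lambda\ge m$.

Take $m=A\cdot BQ^{3R}$ for a large integer constant $A=A(K)$, and take $\ell=Q^R(\lambda+1)$. Then $BR\le\ell=O_K(BQ^{4R})$. Suppose, for a contradiction, that
\begin{equation}\label{eq:few}
Q^{4R}\le\kappa\cdot\min\{a/B,\;n^{\delta/8}\}
\end{equation}
for a small enough constant $\kappa=\kappa(K)>0$. As $B\le n^{\delta/8}$, condition~\eqref{eq:ell} holds. Write the $\lambda$ permutations on the $\lambda$ level-$R$ sites to obtain a target $z^*(\xi)$. By Claim~\ref{clm:close}, $G(z^*(\xi))$ satisfies the promise, and it is one cycle exactly when $\GIP(\xi)=1$.

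Choose $\xi$ uniformly and the embedding at random. Some deterministic algorithm in the support errs with probability at most $1/3$ on this distribution. Fix it. Then fix an embedding that satisfies Theorem~\ref{thm:elim} and on which the error over $\xi$ is at most $2/5$.

The players now simulate the algorithm on $G(z^*(\xi))$, with $h$ equal to the true sequence of broadcasts. Suppose they know $\beta_1,\dots,\beta_{t-1}$. They first run the procedure in part~(ii). Each read of $z^*$ costs one bit, announced by a player who sees it.

By part~(i), the inbox of each machine in round $t$ is then a publicly known function of fewer than $K$ bits of $\xi$. The same is true of its contribution to $\beta_t$. Some player sees all these bits, and we assign the machine to the first such player. Each player announces the sum of the contributions of its machines. Because $\A$ is commutative, these $K$ sums determine $\beta_t$.

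After $R$ rounds the players know the output. They have communicated at most
\[
KBR+\sum_{t=1}^R\phi_t\le 3Q^{2R}(BR+10)\le 33\,BQ^{3R}
\]
bits. For large $A$ this contradicts Fact~\ref{fact:bns}. So~\eqref{eq:few} is false, and the theorem follows since $Q\le J$. \qed

\section{Round Elimination via Sensitive Blocks}\label{sec:elim}

We prove Theorem~\ref{thm:elim} by passing from level $t$ to level $t+1$. Fix $0\le t<R$, and put
\[
L=Q^t,\qquad N=\lfloor n^{\delta/2}/3\rfloor.
\]
Note that $L\le\ell\le N$. In this section, ``stable'' means $(\delta,J)$-stable.

\subsection{Cut Wires Look Independent}

Let $H_t$ be the graph in which every level-$t$ site is cut and every other site is $\id$. Divide the columns into $\ell/L$ consecutive \emph{strips} of $L$ columns each. In $H_t$, a strip consists of five paths on $L$ vertices. Each path is specified by the dart entering its leftmost vertex. Let $D_t$ be the tuple of these $5\ell/L$ darts.

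In the \emph{ideal experiment}, we choose $H\in\G_n$ uniformly and then choose $5\ell/L$ independent uniform darts of $H$.

\begin{claim}\label{clm:dom}
Every value of $(H_t,D_t)$ is at most $n^7$ times as likely under the random embedding as in the ideal experiment.
\end{claim}

\begin{proof}
The pair $(H_t,D_t)$ determines the names of the wire vertices and of the ends of the $s=5(\ell/L-1)$ level-$t$ anchors. Undoing the cuts then determines the names along the background paths.

The background has $n-5\ell-2$ edges, and each anchor rules out at most three of them. So each anchor is chosen from at least $2(n-21\ell)$ darts. A given value therefore has probability at most $1/\big((n-1)!\,(2(n-21\ell))^s\big)$.

Orienting cycles shows that $|\G_n|\le n!$, so the ideal probability is at least $1/\big(n!\,(2n)^{s+5}\big)$. The ratio is at most $n(2n)^5(1-21\ell/n)^{-5\ell}=O(n^6)$, because $\ell^2=o(n)$.
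\end{proof}

The \emph{distance} between two graphs is the size of the symmetric difference of their edge sets. Let $\Delta=20\ell+4JN$. Call $H\in\G_n$ \emph{tame} if it has at most $10\ell+2$ cycles and every inbox function $I_j(M,h,\cdot)$ is stable at every graph of $\G_n$ within distance $\Delta$ of $H$.

\begin{claim}\label{clm:tame}
The graph $H_t$ is tame with probability at least $1-1/n$.
\end{claim}

\begin{proof}
The all-$\id$ configuration gives two cycles, and $H_t$ has at most $10\ell$ edges outside that graph. This bounds the number of cycles. There are at most $Rn^C2^{BR}$ inbox functions, and at most $n^{2\Delta}$ graphs within distance $\Delta$ of a given one. By Claim~\ref{clm:dom}, the second condition fails with probability at most
\[
n^7\cdot Rn^C2^{BR}\cdot n^{2\Delta}\cdot e^{-n^\delta}.
\]
This is below $1/n$, since $BR\le\ell$ and $\Delta=O(n^{\delta/2})$.
\end{proof}

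\subsection{Large Sensitive Blocks Are Rare}

Fix a tame $H$, a graph $G'\in\G_n$ within distance $20\ell$ of $H$, and an inbox function $f$.

A \emph{piece} consists of $J=5Q$ darts of $H$, arranged in $Q$ groups of five, and a \emph{pattern} $w\in\Sigma^{Q-1}$. Each dart gives a walk on $L+2$ vertices in $H$. To \emph{apply} the piece, do the following for every $g$ with $w_g\ne\bot$. Let the five walks of group $g$ end with the darts $(u_\alpha,x_\alpha)$, and let those of group $g+1$ begin with the darts $(y_\alpha,u'_\alpha)$. Delete these ten edges, and add the edges $x_\alpha y_\alpha$ and $u_\alpha u'_{w_g(\alpha)}$. On $Q$ consecutive strips of $H_t$, this is exactly the effect of changing the $Q-1$ sites between them from $\bot$ to $w$.

A collection of pieces is \emph{clear} if:
\begin{itemize}
\item[$\circ$] its walks are pairwise vertex-disjoint paths;
\item[$\circ$] they avoid every endpoint of an edge on which $H$ and $G'$ differ; and
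\item[$\circ$] none of the pairs $x_\alpha y_\alpha$ above, for any $g$, is an edge of $H$.
\end{itemize}
Subcollections of a clear collection are clear. Applying a clear collection $T$ to $G'$ gives a graph in $\G_n$, and we write $f(T)$ for the value of $f$ on that graph. A \emph{random piece} has independent uniform darts and a uniform pattern.

\begin{claim}\label{clm:step}
Let $T$ be a clear collection of at most $N$ pieces, and let $W$ be a random piece. With probability at least $1-2n^{-\delta}$, the collection $T+W$ is clear and $f(T+W)=f(T)$.
\end{claim}

\begin{proof}
A walk fails to be a path only if it lies on a cycle of length at most $L+1$. There are $O(\ell L)$ vertices on such cycles. Each walk of $W$ must also avoid $O(\ell+NL)$ vertices, which it fails to do with probability $O(L(\ell+NL)/n)$. Each pair $x_\alpha y_\alpha$ is an edge with probability $2/n$. So $T+W$ fails to be clear with probability $O(N\ell^2/n)=O(n^{\delta-1})\le n^{-\delta}$.

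Let $G_T$ be the result of applying $T$ to $G'$. It is within distance $\Delta$ of $H$, so $f$ is stable at $G_T$. If $T+W$ is clear, then the walks of $W$ are also walks of $G_T$, and applying $W$ gives a reconnection of $G_T$. A given tuple of darts has probability $(2n)^{-J}$ in either graph. Hence the probability that $T+W$ is clear and $f$ changes is at most $n^{-\delta}$.
\end{proof}

A collection is \emph{critical} if it is clear and removing any one of its pieces changes $f$.

\begin{lemma}[Counting sensitive blocks]\label{lem:crit}
For $1\le b\le N$, a collection of $b$ independent random pieces is critical with probability at most $2/\binom Nb$.
\end{lemma}

\begin{proof}
Let $\mu$ be this probability. Draw independent random pieces $W_1,\dots,W_N$, and write $W_T=\{W_j:j\in T\}$. For $T\subseteq[N]$ of size $b$, let $E_T$ be the event that $W_T$ is critical, $W_{[N]}$ is clear, and
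\[
f(W_{[N]\setminus\{j\}})=f(W_{T\setminus\{j\}})\qquad\text{for all } j\in\{0,1,\dots,N\}.
\]
The case $j=0$ says that $f(W_{[N]})=f(W_T)$.

Condition on a critical $W_T$. For each $j$, start from $W_{T\setminus\{j\}}$ and add the pieces outside $T\cup\{j\}$ one at a time. By Claim~\ref{clm:step}, the probability that any of these steps spoils clearness or changes $f$ is at most $(N+1)N\cdot2n^{-\delta}\le1/2$. Thus $\Pr[E_T]\ge\mu/2$.

On $E_T$, the set of $j\in[N]$ with $f(W_{[N]\setminus\{j\}})\ne f(W_{[N]})$ is exactly $T$. So the events $E_T$ are disjoint, and $\binom Nb\mu/2\le1$.
\end{proof}

\subsection{Freezing a Small Core}

Fix a target $z^*$, a sequence $h$, a set $F$ of at most $\phi_t$ level-$t$ sites, and an \emph{offset} $r\in\{1,\dots,Q-1\}$. The \emph{grid} consists of the sites $jL$ with $j\equiv r\pmod Q$. It divides the strips into \emph{cells}. The \emph{inner sites} of a cell are the level-$t$ sites between two of its strips.

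The two end cells have no inner site of level $t+1$. Every other cell has $Q$ strips and $Q-1$ inner sites, exactly one of which is of level $t+1$. No level-$(t+1)$ site is on the grid.

A \emph{core} is a set $\core$ of cells that includes the two end cells and every cell that contains or borders a site of $F$. Let $X(\core)$ be the set of configurations in $\Omega_t(F)$ that agree with $z^*$ on the inner sites of the core cells and are cut at every grid site outside $F$. This is a product set with one coordinate for each non-core cell, namely its pattern. To \emph{reset} a cell is to cut all its inner sites.

For a machine $M$, let $f_M(z)=I_{t+1}(M,h,G(z))$. A \emph{chain} for $M$ consists of disjoint nonempty sets $T_1,\dots,T_k$ of non-core cells and configurations $z^1,\dots,z^k\in X(\core)$ such that:
\begin{itemize}
\item[$\circ$] $|T_1|+\dots+|T_{k-1}|<K\le|T_1|+\dots+|T_k|$;
\item[$\circ$] in $z^i$, every non-core cell outside $T_1\cup\dots\cup T_i$ is reset; and
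\item[$\circ$] resetting any one cell of $T_i$ in $z^i$ changes $f_M$.
\end{itemize}

\begin{claim}\label{clm:chain}
If $f_M$ depends on at least $K$ cells on $X(\core)$, then $M$ has a chain.
\end{claim}

\begin{proof}
Let $Y$ be the union of the sets found so far, and suppose $|Y|<K$. Then $f_M$ depends on a cell outside $Y$. So for some $z\in X(\core)$, resetting all non-core cells outside $Y$ changes $f_M$. Choose such a $z$ in which as few of those cells as possible are not reset. These cells form the next set. By minimality, resetting any one of them changes $f_M$.
\end{proof}

The \emph{freezing procedure} starts from the smallest core. While some machine has a chain, it takes the first chain in a fixed order and adds its cells to the core. It reads $z^*$ only at the level-$R$ sites of core cells, and there is at most one such site per cell. When it stops, every $f_M$ depends on fewer than $K$ cells on $X(\core)$.

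\begin{lemma}[The core is small]\label{lem:core}
With probability at least $1-2/n$ over the embedding, for all $z^*$, $h$, $F$ and $r$, the freezing procedure adds fewer than $K\phi_t$ cells.
\end{lemma}

\begin{proof}
By Claims~\ref{clm:dom} and~\ref{clm:tame}, it suffices to prove the following for each tame $H$. Over independent uniform darts $D$, the probability that $(H,D)$ comes from an embedding for which the lemma fails is at most $n^{-8}$. We take a union bound over descriptions of a run that adds $s\ge K\phi_t$ cells.

A description starts with $h$, $r$, $F$, and the values of $z^*$ on $F$ and on the initial core. The number of choices is at most
\[
2^{BR}\cdot Q\cdot(120^3\ell)^{\phi_t}\le 2^{BR}Q\,n^{\phi_t}.
\]
Next it says how the $s$ cells are split into sets and chains, in at most $3^s$ ways. It also names the machine of each chain. There are at most $s/K$ chains, so this takes at most $n^{Cs/K}\le n^{\delta s/20}$ choices.

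Finally it lists the sets in order. For a set $T_i$ of size $b$, it gives:
\begin{itemize}
\item[$\circ$] the cells of $T_i$, in at most $\binom\ell b$ ways;
\item[$\circ$] the values of $z^*$ on these cells, in at most $120^b$ ways;
\item[$\circ$] the patterns of $z^i$ on the earlier cells of the same chain, in at most $121^{QK}$ ways;
\item[$\circ$] the patterns of $z^i$ on $T_i$.
\end{itemize}

Expose the darts of the initial core, and then the darts of each set in turn. Consider the moment before $T_i$ is exposed. We may assume that the exposed darts are consistent with some embedding. Let $G'$ be the graph of $z^i$ with all of $T_i$ reset. Every level-$t$ site that is not cut in this configuration lies between two exposed strips. So $G'$ is determined by $H$, the exposed darts and the description. It is within distance $20\ell$ of $H$.

In any embedding, the cells of $T_i$ with their patterns form a clear collection of pieces for $H$ and $G'$. This is because anchors are disjoint, and the grid sites bordering non-core cells are cut. By the definition of a chain, the collection is critical for $I_{t+1}(M,h,\cdot)$.

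The darts of $T_i$ are independent of everything exposed so far. By Lemma~\ref{lem:crit}, the conditional probability of being critical, summed over the patterns on $T_i$, is at most $121^{(Q-1)b}\cdot2/\binom Nb$. Summing over the other choices for $T_i$ as well gives at most
\[
2\cdot121^{QK}\cdot121^{Qb}\cdot\frac{\binom\ell b}{\binom Nb}\le\Big(\frac{2\cdot121^{Q(K+1)}\,\ell}{N}\Big)^b\le n^{-\delta b/5}.
\]
Multiplying over the sets, the total probability is at most
\[
2^{BR}Q\,n^{\phi_t}\sum_{s\ge K\phi_t}\big(3\,n^{\delta/20}\,n^{-\delta/5}\big)^s
\le 2^{BR+1}Q\,n^{\phi_t-\delta K\phi_t/10}
\le 2^{BR+1}Q\,n^{-\phi_t}.
\]
The last step uses $\delta K\ge20$. Since $\phi_t\ge BR+10$, this is at most $n^{-8}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:elim}}

With probability at least $1-2R/n=1-o(1)$, Lemma~\ref{lem:core} holds for every $t<R$. Fix such an embedding, and fix $z^*$ and $h$. We argue by induction on $t$. To start the induction, regard the entries of the adjacency matrix as the machines of round $0$. Each depends on at most one site, and each first inbox is a list of messages from them.

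Suppose $F_t$ has been found. For each offset $r$, run the freezing procedure with $F=F_t$, and call the final core $\core_r$. It has at most $2\phi_t+2+K\phi_t\le(K+3)\phi_t$ cells. Let $F_{t+1}$ consist of the level-$(t+1)$ sites that lie in $F_t$ or are inner sites of a cell in some $\core_r$. Then
\[
|F_{t+1}|\le\phi_t+(Q-1)(K+3)\phi_t\le Q^2\phi_t=\phi_{t+1}.
\]
The same count bounds the number of reads of $z^*$. The procedure uses $h$ only through the inboxes $I_{t+1}$. This proves part~(ii). Note also that $\Omega_{t+1}(F_{t+1})\subseteq\Omega_t(F_t)$.

For part~(i), suppose the inbox $f_M$ depends on $K$ sites $i_1,\dots,i_K$ on $\Omega_{t+1}(F_{t+1})$. For each $j$, choose $z_j,z'_j\in\Omega_{t+1}(F_{t+1})$ that differ only at $i_j$ and give $M$ different inboxes. Then some machine $M_j$ behaves differently toward $M$ in round $t$: it sends different messages, or it sends a message in only one of the two cases.

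Let $U$ be the set of sites on which the round-$t$ inbox of at least one of $M_1,\dots,M_K$ depends, on $\Omega_t(F_t)$. By induction, $|U|\le K(K-1)<Q-1$. The $Q-1$ grids are disjoint, so the grid of some offset $r$ misses $U$.

In every $z_j$ and $z'_j$, cut all sites of this grid that are outside $F_t$. The new configurations still lie in $\Omega_t(F_t)$, and they agree with the old ones on $U$. So the inbox of $M_j$ is unchanged, and $f_M$ still takes different values on the $j$-th pair.

The new configurations also lie in $X(\core_r)$. Indeed, an inner site of a core cell either belongs to $F_{t+1}$ or is not of level $t+1$, and in both cases it has its target value. Each $i_j$ is a level-$(t+1)$ site outside $F_{t+1}$, so it is an inner site of a non-core cell. Distinct sites $i_j$ lie in distinct cells. Hence $f_M$ depends on $K$ cells on $X(\core_r)$. By Claim~\ref{clm:chain}, $M$ has a chain, which contradicts the fact that the freezing procedure stopped. \qed

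\section{Directed Cycles and Adaptivity}

\subsection{Proof of Theorem~\ref{thm:directed}}

The input is the list of pairs $(i,\pi(i))$ for a permutation $\pi$. If $\pi$ has $c$ cycles, then $n-c$ has the same parity as the number of inversions, that is, of pairs $i<j$ with $\pi(i)>\pi(j)$. So it suffices to count inversions.

Write vertex names in base $b=\lceil n^{\eps/3}\rceil$, using $O(1/\eps)$ digits, most significant first. An inversion has \emph{type} $(g,g')$ if $i$ and $j$ first differ in digit $g$, and $\pi(i)$ and $\pi(j)$ first differ in digit $g'$.

For each type, group the vertices $i$ by the first $g-1$ digits of $i$ together with the first $g'-1$ digits of $\pi(i)$. Within a group, let $n_{x,y}$ count the vertices for which digit $g$ of $i$ is $x$ and digit $g'$ of $\pi(i)$ is $y$. The group contributes
\[
\sum_{x<x',\;y>y'}n_{x,y}\,n_{x',y'}
\]
inversions of this type.

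Each type has at most $n$ nonzero counts in total. Each group has at most $b^2\le S$ of them, so its counts fit on one machine. Computing the counts, gathering each group, and adding the contributions take a constant number of sorting and prefix-sum steps. These run in $O(1/\eps)$ rounds with linear memory~\cite{GSZ}. We handle the $O(1/\eps^2)$ types in parallel. \qed

\begin{remark}
With aggregation, one round is enough. Use one machine for each pair $i<j$, let it read $\pi(i)$ and $\pi(j)$, and aggregate the inversion indicators by XOR.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:sep}}

Take $\OCTC_a$ with $a=\lfloor S/2\rfloor$, under the promise that vertex $1$ lies on the cycle of length $a$ when there are two cycles. In $\ampc$, one machine walks $a$ steps from vertex $1$ and checks whether it has returned. This takes one round.

Now consider an $R$-round $\mpc$ algorithm in which machine $v$ starts with the names of the two neighbors of $v$. Its input is a string of $2n\lceil\log n\rceil$ bits. On every such string, each machine receives at most $S$ messages per round. Fix the random bits of the algorithm.

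We recall the degree argument of~\cite{RVW,CMT}, which shows that every Boolean function of a round-$t$ inbox has degree at most $S^t$ in the input bits. For $t=1$ the inbox has at most $S$ bits. For $t>1$, let $\chi_e$ indicate that the inbox contains a given pair $e$ of a sender and a message. This is a Boolean function of the sender's previous inbox, so it has degree at most $S^{t-1}$. The indicator that the inbox equals a set $E$ is
\[
\sum_{E'\supseteq E}(-1)^{|E'\setminus E|}\prod_{e\in E'}\chi_e .
\]
Every product of more than $S$ factors is identically zero. So this indicator has degree at most $S^t$, and the same holds for any sum of such indicators.

Midrij\=anis~\cite{Mid} proved that a total Boolean function of degree $d$ has a decision tree of depth at most $2d^3$. Apply this to the indicator of the inbox that a machine receives on $G$. That inbox is then determined by at most $2S^{3R}$ input bits, and hence by at most $4S^{3R}$ edges of $G$.

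If $R\le\frac16\log_S n$, this is at most $4\sqrt n$ edges. By Lemma~\ref{lem:cert}, the algorithm is $(1/3,J)$-stable for every constant $J$. Theorem~\ref{thm:main} with $B=1$ then gives $R=\Omega(\log\min\{a,n^{1/24}\})=\Omega(\log S)$. In either case $R=\Omega(\min\{\log S,\log_S n\})$. \qed

\end{document}
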